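\documentclass[11pt, a4paper, reqno]{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath, amssymb, amsthm, esint}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}{Assumption}
\renewcommand{\theassumption}{\Alph{assumption}}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Sph}{\mathbb S}
\newcommand{\F}{\mathcal F}
\newcommand{\Pl}{\mathcal P}
\newcommand{\Lie}{\mathcal L}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Scal}{Scal}

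\title[Wirtinger inequalities and curvature quantization]
{Wirtinger inequalities and curvature quantization for minimal submanifolds of $\Sph^N$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Simon's quantization conjecture: if the Gauss curvature of a closed connected minimal surface in a unit sphere satisfies
\[
\frac{2}{(s+1)(s+2)}\le K\le\frac{2}{s(s+1)}
\]
for an integer $s\ge1$, then $K$ is identically one of the two bounds. In every dimension $n\ge3$ we prove the corresponding statement for sectional curvature for all but finitely many $s$, uniformly in the codimension. We also treat minimal surfaces of constant K\"ahler angle in complex projective space.

In higher dimensions the main tool is a sharp inequality between the induced metric and any round metric with proportional volume form. It comes from applying a Wirtinger inequality to the position vector. It shows that, near the round sphere, a condition on the Ricci curvature already forces quantization.
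\end{abstract}
\maketitle

\section{Introduction}

A round $n$-sphere that is minimally immersed in a unit sphere $\Sph^N$ cannot have arbitrary curvature. Its coordinate functions are eigenfunctions of the Laplacian with eigenvalue $n$, so the curvature is one of the numbers
\[
K_l=\frac{n}{l(l+n-1)},\qquad l=1,2,\dots.
\]
Spherical harmonics of degree $l$ realize the value $K_l$; see Calabi \cite{Calabi} and do Carmo and Wallach \cite{dCW}. Two strands of work bear on what remains of this quantization when the curvature varies: gap theorems for minimal submanifolds, and inequalities that turn gaps in a spectrum into geometric estimates.

The first strand goes back to Simons \cite{Simons}. In 1980 U.~Simon conjectured that a closed minimal surface in $\Sph^N$ with $K_{s+1}\le K\le K_s$ has $K\equiv K_s$ or $K\equiv K_{s+1}$; see \cite{KS, LS}. The case $s=1$ is due to Benko, Kothe, Semmler and Simon \cite{BKSS}, and the case $s=2$ to Kozlowski and Simon \cite{KS}. For larger $s$ there are results under additional hypotheses, for instance in \cite{BJRW, LS}. Ding, Ge and Li \cite{DGL1, DGL2} recently obtained pinching theorems in the third gap from integral identities of Simons type. The question makes sense in every dimension, with sectional curvature in place of $K$, and there the case $s=1$ is a theorem of Itoh \cite{Itoh}. For the first gap of the second fundamental form, see the recent work of Ge, Jia and Li \cite{GJL}. We know of no earlier solution for a complete gap with $n=2$ and $s\ge3$, or with $n\ge3$ and $s\ge2$.

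The second strand starts from the fact that a polynomial which is nonnegative on the spectrum of an operator gives an integral inequality. Kwong and Lee \cite{KL} obtained higher order Wirtinger inequalities on the circle in this way. Fan and Kwong \cite{FK} applied them to the position vector of a closed curve in $\R^n$, used the constant-speed condition to identify the terms geometrically, and obtained isoperimetric inequalities and rigidity in any codimension.

Here we carry the idea of \cite{FK} over to Simon's problem. The curve becomes a minimal submanifold, and the constant-speed condition becomes the condition that the immersion is isometric. Throughout the introduction, $M^n$ is a closed connected minimally immersed submanifold of $\Sph^N$, with $N$ arbitrary.

\begin{theorem}[Curvature quantization]\label{thm:main}
For each $n\ge2$ there is an integer $s_n$, with $s_2=1$, such that the following holds. If the sectional curvature of $M^n$ satisfies
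\[
K_{s+1}\le\sec\le K_s
\]
for some $s\ge s_n$, then $\sec\equiv K_s$ or $\sec\equiv K_{s+1}$. In particular, Simon's conjecture holds for every $s\ge1$.
\end{theorem}

For example, the squared length of the second fundamental form of a minimal surface is $S=2-2K$. The cases $s=3$ and $s=4$ say that each of the conditions
\[
\frac53\le S\le\frac95,\qquad\qquad \frac95\le S\le\frac{28}{15}
\]
forces $S$ to be identically an endpoint.

Theorem \ref{thm:main} follows from a more precise statement. Let $r_{\min}$ and $r_{\max}$ be the extreme values of $\Ric(v,v)/(n-1)$ over all unit tangent vectors $v$ of $M$.

\begin{theorem}\label{thm:ricci}
For each $n\ge3$ there is $\varepsilon_n>0$ with the following property. Suppose that either
\begin{enumerate}
\item $n=2$ and $M$ is covered by the two-sphere, or
\item $n\ge3$ and $0<\max\sec\le(1+\varepsilon_n)\min\sec$.
\end{enumerate}
Then there is an integer $l\ge1$ such that
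\[
\sec\equiv K_l\qquad\text{or}\qquad r_{\min}<K_l<r_{\max}.
\]
\end{theorem}

The constants $\varepsilon_n$ and $s_n$ rely on a compactness theorem and are not computed. For $n\ge3$ we do not settle the finitely many gaps $2\le s<s_n$ in full. There Theorem \ref{thm:ricci} gives the conclusion under the extra pinching in (2).

Case (2) rests on the following inequality. Let $g$ be the induced metric, and let $\bar g$ be a metric on $M$ that is isometric to the unit sphere and whose volume form is a constant multiple of that of $g$. If $0<a\le b$ and no $K_l$ lies in $(a,b)$, then
\begin{equation}\label{eq:intro}
\frac1n\fint_M\bigl(ab\,\tr_{\bar g}g+\tr_g\bar g\bigr)\ge a+b .
\end{equation}
Neither the codimension nor the second fundamental form appears here. We choose $\bar g$ by a variant of Ebin's slice construction \cite{Ebin}, and show that it differs from a multiple of $g$, in $L^2$, by strictly less than the oscillation of the normalized Ricci curvature. With $a=r_{\min}$ and $b=r_{\max}$, this is compatible with \eqref{eq:intro} only when $g$ is round.

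For surfaces no comparison metric is needed, because Wirtinger inequalities hold for the induced metric itself. We derive them from two-sided eigenvalue bounds (Theorem \ref{thm:clusters}), using the raising and lowering operators familiar from Guillemin and Kazhdan \cite{GK} and from the theory of Landau levels. For the Laplacian on functions, we credit the lower bound in Theorem \ref{thm:clusters}, and the use of these operators to count eigenvalues, to Lin, Wang and Xu \cite{LWX}, a preprint that we quote from memory. Simon's conjecture needs the matching upper bound as well, and we prove both bounds in full.

Section \ref{sec:prelim} fixes notation and records the Wirtinger inequality on the round sphere. Section \ref{sec:ineq} proves \eqref{eq:intro} and the eigenvalue bounds for two-spheres. Section \ref{sec:surfaces} deduces Simon's conjecture and its analogue in $\C P^N$. Section \ref{sec:higher} treats dimensions $n\ge3$.

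\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
Except in Subsection \ref{subsec:cp}, our submanifolds are as follows.

\begin{assumption}\label{ass:A}
$(M^n,g)$ is a smooth closed connected Riemannian manifold with $n\ge2$, and $x:M\to\Sph^N\subset\R^{N+1}$ is a minimal isometric immersion.
\end{assumption}

With the convention $\Delta=\Div\nabla$, this means that
\begin{equation}\label{eq:minimal}
|x|=1,\qquad dx\cdot dx=g,\qquad -\Delta_gx=nx .
\end{equation}
We write $g_0$ for the unit round metric on $\Sph^n$. The distinct eigenvalues of $-\Delta_{g_0}$ are
\[
\mu_l=l(l+n-1),\qquad l\ge0,
\]
so that $K_l=n/\mu_l$ for $l\ge1$. The symbol $\fint$ denotes an average. The eigenvalues of a self-adjoint elliptic operator $A$ that is bounded below are listed with multiplicity as $\lambda_0(A)\le\lambda_1(A)\le\cdots$.

\subsection{Wirtinger inequalities on the round sphere}
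For $n=1$, $(\alpha,\beta)=(1,4)$ and $f$ the velocity of a closed curve, the next proposition is the second order inequality used in \cite{KL, FK}. The proof is the same in all dimensions.

\begin{proposition}\label{prop:wirtinger}
Let $0<\alpha\le\beta$, and suppose that no $\mu_l$ lies in $(\alpha,\beta)$. Let $f\in C^1(\Sph^n,\R^m)$ have zero mean, and let $y$ solve $-\Delta_{g_0}y=f$. Then
\begin{equation}\label{eq:wirtinger}
\int_{\Sph^n}\bigl(|df|^2-(\alpha+\beta)|f|^2+\alpha\beta|dy|^2\bigr)\ge0 .
\end{equation}
Equality holds exactly when every spherical harmonic occurring in $f$ has eigenvalue $\alpha$ or $\beta$.
\end{proposition}

\begin{proof}
Expand $f=\sum_{l\ge1}f_l$ in spherical harmonics. Up to a constant, $y=\sum_{l\ge1} f_l/\mu_l$. The left side of \eqref{eq:wirtinger} is therefore
\[
\sum_{l\ge1}\frac{(\mu_l-\alpha)(\mu_l-\beta)}{\mu_l}\int_{\Sph^n}|f_l|^2,
\]
and each term is nonnegative.
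\end{proof}

\section{Wirtinger inequalities in variable curvature}\label{sec:ineq}

\subsection{An inequality for minimal spheres}
We apply Proposition \ref{prop:wirtinger} to the position vector. Each of the three relations in \eqref{eq:minimal} takes care of one term.

\begin{theorem}\label{thm:inequality}
Suppose that Assumption \ref{ass:A} holds. Let $\Phi:M\to\Sph^n$ be a $C^1$ diffeomorphism such that the volume form of $\bar g=\Phi^*g_0$ is a constant multiple of that of $g$. If $0<a\le b$ and no $K_l$ lies in $(a,b)$, then
\begin{equation}\label{eq:inequality}
\frac1n\fint_M\bigl(ab\,\tr_{\bar g}g+\tr_g\bar g\bigr)\ge a+b .
\end{equation}
\end{theorem}

\begin{proof}
Averages with respect to $g$ and $\bar g$ agree. By \eqref{eq:minimal}, $x$ has zero mean, and
\[
\fint|x|^2=1,\qquad \fint|dx|_{\bar g}^2=\fint\tr_{\bar g}g .
\]
Solve $-\Delta_{g_0}y=x\circ\Phi^{-1}$, and regard $y$ as a $C^1$ map on $M$. Put
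\[
J=\fint|dy|^2_{\bar g}=\fint x\cdot y .
\]
At a given point, choose a $\bar g$-orthonormal basis $e_i$ in which $g$ is diagonal with entries $t_i$. Then $|dx(e_i)|^2=t_i$, so
\[
\langle dx,dy\rangle_g=\sum_i t_i^{-1}dx(e_i)\cdot dy(e_i)
\le\Bigl(\sum_it_i^{-1}\Bigr)^{1/2}|dy|_{\bar g}.
\]
Testing $-\Delta_gx=nx$ against $y$ now gives
\[
nJ=\fint\langle dx,dy\rangle_g\le\Bigl(\fint\tr_g\bar g\Bigr)^{1/2}J^{1/2},
\qquad\text{hence}\qquad n^2J\le\fint\tr_g\bar g .
\]
Proposition \ref{prop:wirtinger} applies with $\alpha=n/b$ and $\beta=n/a$, and yields
\[
0\le\fint\tr_{\bar g}g-\frac na-\frac nb+\frac1{ab}\fint\tr_g\bar g .
\]
Multiply by $ab/n$.
\end{proof}

\begin{remark}\label{rem:scale}
Inequality \eqref{eq:inequality} remains true when $(g,a,b)$ is replaced by $(cg,a/c,b/c)$ with $c>0$. For $g=\bar g/K$ it reads $(K-a)(K-b)\ge0$. So for $[a,b]=[K_{s+1},K_s]$ it is an equality on the standard immersions of degrees $s$ and $s+1$.
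\end{remark}

\subsection{Eigenvalue clusters on two-spheres}
In this subsection $M$ is an oriented two-sphere with an arbitrary smooth metric of Gauss curvature $K$. For a Hermitian line bundle $L$ with a unitary connection, define the curvature function $B$ by
\[
\nabla^2_{e_1,e_2}u-\nabla^2_{e_2,e_1}u=-iBu,
\]
where $e_1,e_2$ is an oriented orthonormal frame. The degree of $L$ is $d=\frac1{2\pi}\int_MB$. We view $TM$ as a complex line bundle by setting $ie_1=e_2$. It has curvature function $K$ and degree $2$.

We need the following standard strict form of the min-max principle.

\begin{lemma}\label{lem:strict}
Let $A=\nabla^*\nabla+W$ on $L$, with $W$ smooth and real. If $V\ge0$ is smooth and not identically zero, then $\lambda_k(A+V)>\lambda_k(A)$ for every $k$.
\end{lemma}

\begin{proof}
Choose a section $u$ of unit $L^2$ norm in the span of the first $k+1$ eigensections of $A+V$, orthogonal to the first $k$ eigensections of $A$. Then
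\[
\lambda_k(A)\le\langle Au,u\rangle\le\langle(A+V)u,u\rangle\le\lambda_k(A+V).
\]
If the two ends agree, then $u$ is an eigensection of $A$ that vanishes on the nonempty open set $\{V>0\}$. This contradicts unique continuation \cite{Aronszajn}.
\end{proof}

\begin{theorem}\label{thm:clusters}
Suppose that $B\ge0$ is constant, and put $N_l=l(l+d)$. If $l\ge0$ and $N_l\le k<N_{l+1}$, then the operator $\nabla^*\nabla$ on $L$ satisfies
\begin{equation}\label{eq:clusters}
l(l+1)\min K\le\lambda_k(\nabla^*\nabla)-(2l+1)B\le l(l+1)\max K .
\end{equation}
Both inequalities are strict if $l\ge1$ and $K$ is not constant.
\end{theorem}

\begin{proof}
For $j\ge0$, the bundle $L_j=L\otimes TM^{\otimes j}$ has curvature function $B_j=B+jK$ and degree $d+2j\ge0$. Define
\[
D_j:\Gamma(L_j)\to\Gamma(L_{j+1}),\qquad D_ju=(\nabla_{e_1}u+i\nabla_{e_2}u)\otimes e_1 .
\]
Rotating the frame through an angle $t$ multiplies the two factors by $e^{-it}$ and $e^{it}$, so $D_j$ is well defined. Up to a bundle isomorphism, it is the $\bar\partial$ operator of $L_j$. A holomorphic line bundle of degree $e\ge0$ on the Riemann sphere has $h^0=e+1$ and $h^1=0$. Thus
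\begin{equation}\label{eq:kernels}
\dim\ker D_j=d+2j+1=N_{j+1}-N_j,\qquad \ker D_j^*=0 .
\end{equation}

Put $A_j=D_j^*D_j$. Reading products as second covariant derivatives, we have on $L_j$
\begin{align*}
A_j&=-(\nabla_1-i\nabla_2)(\nabla_1+i\nabla_2)=\nabla^*\nabla-B_j &&(j\ge0),\\
D_{j-1}D_{j-1}^*&=-(\nabla_1+i\nabla_2)(\nabla_1-i\nabla_2)=\nabla^*\nabla+B_j=A_j+2B+2jK &&(j\ge1).
\end{align*}
The operators $D_{j-1}^*D_{j-1}$ and $D_{j-1}D_{j-1}^*$ have the same positive eigenvalues, with the same multiplicities. By \eqref{eq:kernels}, the numbers
\[
\sigma_j=\lambda_{k-N_j}(A_j),\qquad 0\le j\le l,
\]
therefore satisfy $\sigma_l=0$ and
\[
\sigma_{j-1}=\lambda_{k-N_j}(A_j+2B+2jK),\qquad 1\le j\le l .
\]
The min-max principle gives
\[
2B+2j\min K\le\sigma_{j-1}-\sigma_j\le2B+2j\max K .
\]
If $K$ is not constant, both inequalities are strict by Lemma \ref{lem:strict}, applied with $V=2j(K-\min K)$ and with $V=2j(\max K-K)$. Sum over $j=1,\dots,l$ and use $\lambda_k(\nabla^*\nabla)=\sigma_0+B$.
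\end{proof}

\begin{remark}
Take $L$ trivial and $s\ge1$. If $s(s+1)\max K\le\alpha\le\beta\le(s+1)(s+2)\min K$, then \eqref{eq:clusters} shows that $-\Delta$ has no eigenvalue in $(\alpha,\beta)$. Hence \eqref{eq:wirtinger} holds on $M$ itself. If $K$ is not constant, it is strict for every $f\ne0$ of zero mean.
\end{remark}

\section{Quantization for surfaces}\label{sec:surfaces}

\subsection{Simon's conjecture}

\begin{proof}[Proof of Theorem \ref{thm:ricci} for $n=2$]
After passing to a cover, $M$ is an oriented two-sphere. By \eqref{eq:minimal}, $2=\lambda_k(-\Delta)$ for some $k\ge1$. Choose $l\ge1$ with $l^2\le k<(l+1)^2$. Theorem \ref{thm:clusters} for the trivial bundle gives
\[
\min K\le\frac2{l(l+1)}=K_l\le\max K,
\]
and both inequalities are strict unless $K$ is constant.
\end{proof}

\begin{corollary}[Simon's conjecture]\label{cor:simon}
Suppose that Assumption \ref{ass:A} holds with $n=2$, and that $K_{s+1}\le K\le K_s$ for some $s\ge1$. Then $K\equiv K_s$ or $K\equiv K_{s+1}$.
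\end{corollary}

\begin{proof}
Since $K>0$, the surface is covered by the two-sphere. No $K_l$ lies strictly between $K_{s+1}$ and $K_s$. Hence $K\equiv K_l$ for some $l$, and necessarily $l\in\{s,s+1\}$.
\end{proof}

Calabi \cite{Calabi} proved that a minimal two-sphere of constant curvature $K_l$ is congruent to the standard one in a totally geodesic $\Sph^{2l}$. So Corollary \ref{cor:simon} also determines the immersion, up to coverings.

\subsection{Extension to complex projective space}\label{subsec:cp}
Give $\C P^N$ the metric of holomorphic sectional curvature $4$. The K\"ahler angle $\theta$ of an oriented surface is defined by $\cos\theta=\langle Je_1,e_2\rangle$. When it is constant we orient the surface so that $\cos\theta\ge0$, and we put
\[
K_l(\theta)=\frac{2-2(2l+1)\cos\theta}{l(l+1)},\qquad l\ge1 .
\]
Earlier pinching theorems in this setting are in \cite{BJRW, Ogata}.

\begin{theorem}
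Let $M$ be a closed connected oriented minimal surface in $\C P^N$ with constant K\"ahler angle and $0\le\cos\theta<1$. If
\[
0<K_{s+1}(\theta)\le K\le K_s(\theta)
\]
for some $s\ge1$, then $K\equiv K_s(\theta)$ or $K\equiv K_{s+1}(\theta)$.
\end{theorem}

\begin{proof}
Again $M$ is a two-sphere. Let $L$ be the dual of the pulled back tautological bundle. The inclusion of the tautological bundle in $\C^{N+1}$ is a unit section $Z$ of $L\otimes\C^{N+1}$. Its covariant derivative is Hermitian orthogonal to $Z$ and represents the differential of the immersion.

The part of $\nabla^*\nabla Z$ orthogonal to $Z$ represents the mean curvature vector up to sign, so it vanishes. Differentiating $\langle\nabla Z,Z\rangle=0$ gives $\langle\nabla^*\nabla Z,Z\rangle=|\nabla Z|^2=2$, and also
\[
-iB=\langle\nabla_1Z,\nabla_2Z\rangle-\langle\nabla_2Z,\nabla_1Z\rangle=-2i\cos\theta .
\]
Thus $\nabla^*\nabla Z=2Z$ and $B=2\cos\theta\in[0,2)$.

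Since $B\ne2$, the eigenvalue $2$ satisfies \eqref{eq:clusters} with some $l\ge1$. So either $K\equiv K_l(\theta)$ or $\min K<K_l(\theta)<\max K$. The positive terms of the sequence $K_l(\theta)$ form a strictly decreasing initial segment. This excludes the second alternative and forces $l\in\{s,s+1\}$.
\end{proof}

\section{Quantization in higher dimensions}\label{sec:higher}

In this section $n\ge3$, and $C$ denotes constants depending only on $n$. On $\Sph^n$, operators and norms without a metric subscript refer to $g_0$. We write $\|\cdot\|_m$ for the norm of $W^{m,2}$, where $m=-1,0,1$, and we identify vector fields with one-forms.

\subsection{Failure of quantization under a Ricci condition alone}
Some hypothesis like (2) is needed in Theorem \ref{thm:ricci}.

\begin{example}
The minimal hypersurface $\Sph^2(1/\sqrt2)\times\Sph^2(1/\sqrt2)\subset\Sph^5$ has $\Ric=2g$. Thus $r_{\min}=r_{\max}=\frac23$, which lies strictly between $K_2=\frac25$ and $K_1=1$.
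\end{example}

\subsection{The linearized Ricci curvature}
For a metric $g$ on $\Sph^n$, put
\[
\F(g)=\Ric_g-(n-1)g .
\]
By \cite[Theorem 1.174]{Besse}, the linearization $\Pl$ of $\F$ at $g_0$ is given by
\begin{equation}\label{eq:linearization}
2\Pl k=\Box k-2(n-1)k+\Lie_{\Div k}\,g_0-\nabla^2\tr k .
\end{equation}
Here $\Lie$ is the Lie derivative, and
\[
\Box k=\nabla^*\nabla k+2nk-2(\tr k)g_0
\]
is the Lichnerowicz Laplacian, which is nonnegative. Since the Ricci tensor of $g_0$ is parallel, the operators $\tr$, $\Div$, $\nabla^2$ and $Y\mapsto\Lie_Yg_0$ intertwine $\Box$ with the Hodge Laplacians on functions and one-forms. In particular, $\Pl$ commutes with $\Box$.

What matters in the next lemma is that the constant $\frac1n$ is smaller than $\frac1{n-1}$.

\begin{lemma}\label{lem:linear}
Let $k\in W^{1,2}$ be a trace-free symmetric two-tensor on $\Sph^n$ whose divergence is an exact one-form. If $\Pl k=F+G$ with $F\in L^2$ and $G\in W^{-1,2}$, then
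\[
\|k\|_0\le\frac1n\|F\|_0+C\|G\|_{-1},\qquad
\|k\|_1\le C\bigl(\|F\|_0+\|G\|_{-1}\bigr).
\]
\end{lemma}

\begin{proof}
Let a subscript $\nu$ denote the component in the $\nu$-eigenspace of $\Box$. The norm $\|k\|_m^2$ is equivalent to $\sum_\nu(1+\nu)^m\|k_\nu\|_0^2$, with equality for $m=0$. Also $\Pl k_\nu=F_\nu+G_\nu$. By the triangle inequality in $\ell^2$, it suffices to prove that
\begin{equation}\label{eq:modes}
\|\Pl k_\nu\|_0\ge\max\{n,\nu/4\}\,\|k_\nu\|_0 .
\end{equation}

The tensor $k_\nu$ is trace-free, so we may assume that $\nu\ge2n$. Moreover $\Div k_\nu=d\psi$ for a function $\psi$, possibly zero, with $-\Delta\psi=\nu\psi$. If $-\Delta\phi=\nu\phi$, then the trace-free tensor $T=\nabla^2\phi+\frac\nu n\phi g_0$ satisfies
\begin{equation}\label{eq:hessian}
\Div T=-\frac{n-1}n(\nu-n)\,d\phi,\qquad
\|T\|_0^2=\frac{n-1}n\,\nu(\nu-n)\|\phi\|_0^2 .
\end{equation}
Taking $\phi$ to be a suitable multiple of $\psi$, we obtain $k_\nu=T+U$, where $U$ is trace-free and divergence-free, and $\Box U=\nu U$.

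Commuting derivatives gives $\int\nabla_iU_{jm}\nabla_jU_{im}=-n\|U\|_0^2$. Hence
\[
0\le\int|\nabla_iU_{jm}+\nabla_jU_{mi}+\nabla_mU_{ij}|^2=3\|\nabla U\|_0^2-6n\|U\|_0^2 .
\]
So $\nu\ge4n$ if $U\ne0$. By \eqref{eq:linearization}, $\Pl U=(\frac\nu2-n+1)U$. This gives \eqref{eq:modes} for $U$.

If $T\ne0$, then $\nu$ is an eigenvalue of $-\Delta$ larger than $n$, so $\nu\ge2(n+1)$. From \eqref{eq:linearization} and \eqref{eq:hessian},
\[
\Pl T=-\frac{(n-2)\nu}{2n}\,T+\frac{(n-1)\nu(\nu-n)}{n^2}\,\phi g_0 .
\]
Consequently
\[
\frac{\|\Pl T\|_0^2}{\|T\|_0^2}
=\frac{(n-2)^2\nu^2}{4n^2}+\frac{(n-1)\nu(\nu-n)}{n^2}
=\frac{\nu^2}4-\frac{n-1}n\,\nu\ge\Bigl(\frac\nu2-1\Bigr)^2 .
\]
This gives \eqref{eq:modes} for $T$. Finally, $U$ is $L^2$-orthogonal to all Hessians and to all pure trace tensors. Thus $U\perp T$ and $\Pl U\perp\Pl T$, and \eqref{eq:modes} follows.
\end{proof}

\subsection{Choice of the round metric}
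Fix the H\"older exponent $\gamma=\frac12$.

\begin{proposition}\label{prop:round}
There is $\delta_0=\delta_0(n)>0$ with the following property. Let $g$ be a smooth metric on $\Sph^n$ with the same total volume as $g_0$, and suppose that $\|g-g_0\|_{C^{1,\gamma}}\le\delta\le\delta_0$. Then there is a $C^2$ diffeomorphism $\Phi$ such that $\bar g=\Phi^*g_0$ satisfies $dV_{\bar g}=dV_g$, $\|\bar g-g_0\|_{C^1}\le C\delta$, and
\begin{equation}\label{eq:distance}
\|g-\bar g\|_0\le\Bigl(\frac1n+C\delta\Bigr)\|\F(g)\|_0 .
\end{equation}
Moreover,
\begin{equation}\label{eq:mean}
\Bigl|\int_{\Sph^n}\tr_g\F(g)\,dV_g\Bigr|\le C\|\F(g)\|_0^2 .
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: the diffeomorphism.}
For a small vector field $Y\in C^{2,\gamma}$ that is $L^2$-orthogonal to the Killing fields, put
\[
\Phi_Y(p)=\frac{p+Y(p)}{|p+Y(p)|},\qquad g_Y=\Phi_Y^*g_0 .
\]
Let $\Pi_0$ subtract the mean from a function, and let $\Pi$ be the Hodge projection onto coclosed one-forms, which is bounded on $C^{0,\gamma}$. Near $(g_0,0)$ in $C^{1,\gamma}\times C^{2,\gamma}$, consider the smooth map
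\[
(g,Y)\longmapsto\Bigl(\Pi_0\frac{dV_{g_Y}-dV_g}{dV_{g_0}},\ \Pi\Div(g_Y-g)\Bigr).
\]
Its first component is a $C^{1,\gamma}$ function of zero mean. Its second is a coclosed $C^{0,\gamma}$ form orthogonal to the Killing fields.

Write $Y=\nabla\phi+Y'$ with $\Div Y'=0$. The form $\Div\nabla^2\phi$ is exact. So the derivative in $Y$ at $(g_0,0)$ is
\[
Y\longmapsto\bigl(\Delta\phi,\ (2(n-1)-\Delta_H)Y'\bigr),
\]
where $\Delta_H\ge0$ is the Hodge Laplacian. The second entry equals $\Div\Lie_{Y'}g_0$, and so vanishes exactly on Killing fields. By Schauder theory, the derivative is an isomorphism between the stated spaces.

The implicit function theorem gives a zero $(g,Y)$ with $\|Y\|_{C^{2,\gamma}}\le C\delta$. Put $\Phi=\Phi_Y$, $\bar g=g_Y$ and $k=g-\bar g$. Then $\Div k$ is exact. Since the total volumes agree, $dV_{\bar g}=dV_g$.

\emph{Step 2: the nonlinear terms.}
Put $h=g-g_0$. Expressing $\Ric_g$ through the difference of the Levi-Civita connections of $g$ and $g_0$ gives
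\[
\F(g)=\Div Q_1(h,\nabla h)+Q_2(h,\nabla h),
\]
where $Q_1$ and $Q_2$ are smooth fibre-preserving maps. Suppose for the moment that $\Phi$ is smooth. Then $\F(\bar g)=0$, and both $g$ and $\bar g$ are within $C\delta$ of $g_0$ in $C^1$. The mean value theorem for $Q_1$ and $Q_2$ yields
\begin{equation}\label{eq:remainder}
\|\F(g)-\Pl k\|_{-1}\le C\delta\|k\|_1 .
\end{equation}
Next consider
\[
\mathcal H(g)=\int\bigl(\Scal_g-(n-1)(n-2)\bigr)\,dV_g .
\]
After one integration by parts, this is the integral of a smooth function of $(h,\nabla h)$. Every metric of constant curvature one is a critical point of $\mathcal H$. Taylor's formula at $\bar g$ and the equality of total volumes therefore give
\begin{equation}\label{eq:hilbert}
\Bigl|\int\tr_g\F(g)\,dV_g\Bigr|=|\mathcal H(g)-\mathcal H(\bar g)|\le C\|k\|_1^2 .
\end{equation}
Neither estimate uses the two equations solved in Step 1. Approximating $\Phi$ in $C^2$ by smooth diffeomorphisms, we obtain \eqref{eq:remainder} and the bound on the left side of \eqref{eq:hilbert} for our $\Phi$.

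\emph{Step 3: the estimates.}
Because $dV_g=dV_{\bar g}$,
\[
0=\log\det g-\log\det\bar g=\int_0^1\tr_{\bar g+tk}k\,dt .
\]
Thus $\tr k$ is the contraction of $k$ with a tensor of $C^1$ norm at most $C\delta$. The trace-free part $k^\circ$ of $k$ therefore satisfies
\[
\|k-k^\circ\|_1\le C\delta\|k\|_1 .
\]
Its divergence is exact. By \eqref{eq:remainder}, $\Pl k^\circ=\F(g)+G$ with $\|G\|_{-1}\le C\delta\|k\|_1$.

For small $\delta_0$, the second estimate of Lemma \ref{lem:linear} gives $\|k\|_1\le C\|\F(g)\|_0$ after absorbing the error terms. The first estimate then gives \eqref{eq:distance}, and \eqref{eq:hilbert} gives \eqref{eq:mean}.
\end{proof}

\subsection{Proof of the main theorems}
We use the following standard consequence of Myers' theorem, Klingenberg's injectivity radius estimate and Cheeger--Gromov compactness; see \cite[Chapters 6, 11 and 12]{Petersen}.

\begin{quote}
For every $\delta>0$ there is $\varepsilon=\varepsilon(n,\delta)>0$ such that each closed simply connected Riemannian $n$-manifold with $1\le\sec\le1+\varepsilon$ is isometric to $(\Sph^n,g)$ for a smooth metric $g$ with $\|g-g_0\|_{C^{1,\gamma}}\le\delta$.
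\end{quote}

\begin{proof}[Proof of Theorem \ref{thm:ricci} for $n\ge3$]
The universal cover of $M$ is compact, so we may assume that $M$ is simply connected. Put $a=r_{\min}$ and $b=r_{\max}$, and suppose that no $K_l$ lies in $(a,b)$. We show that $M$ has constant curvature. That curvature is then some $K_l$, because $n$ is an eigenvalue of the Laplacian.

Let $\delta\le\delta_0$ be a small number, to be fixed in terms of $n$. Rescale $g$ to have the volume of the unit sphere, and rescale $a$ and $b$ with it. If $\varepsilon_n$ is small enough, we may identify $M$ with $\Sph^n$ so that
\[
\|g-g_0\|_{C^{1,\gamma}}\le\delta,\qquad |a-1|\le\delta,\qquad|b-1|\le\delta .
\]
Let $\bar g$ be given by Proposition \ref{prop:round}. By Remark \ref{rem:scale}, inequality \eqref{eq:inequality} holds for the rescaled data.

Let $e^{h_1},\dots,e^{h_n}$ be the eigenvalues of $g$ relative to $\bar g$. Let $1+f_1,\dots,1+f_n$ be the eigenvalues of $\Ric_g/(n-1)$ relative to $g$. With averages taken against $dV_g$, put
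\[
v=\frac1n\fint\sum_ih_i^2,\qquad
w=\frac1n\fint\sum_if_i^2,\qquad
m=\frac1n\fint\sum_if_i .
\]
The eigenvalues of $\F(g)$ are $(n-1)f_i$, and $|h_i|\le C\delta$. The $L^2$ norms defined by $g$, $\bar g$ and $g_0$ agree up to factors $1+C\delta$. So \eqref{eq:distance} and \eqref{eq:mean} become
\begin{equation}\label{eq:vw}
v\le(1+C\delta)\Bigl(\frac{n-1}n\Bigr)^2w,\qquad |m|\le Cw .
\end{equation}

Since the volume forms agree, $\sum_ih_i=0$. Hence
\[
\frac1n\fint\sum_ie^{\pm h_i}\le1+\frac{1+C\delta}2\,v .
\]
Inserting this in \eqref{eq:inequality} gives $a+b\le(1+ab)\bigl(1+\frac{1+C\delta}2v\bigr)$, and so
\begin{equation}\label{eq:upper}
(1-a)(b-1)\le(1+C\delta)\,v .
\end{equation}
On the other hand, $a\le1+f_i\le b$ everywhere. Averaging $(1+f_i-a)(b-1-f_i)\ge0$ and using \eqref{eq:vw}, we get
\begin{equation}\label{eq:lower}
(1-a)(b-1)\ge w-(a+b-2)m\ge(1-C\delta)\,w .
\end{equation}
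Together, \eqref{eq:vw}, \eqref{eq:upper} and \eqref{eq:lower} give
\[
(1-C\delta)\,w\le(1+C\delta)\Bigl(\frac{n-1}n\Bigr)^2w .
\]
For $\delta$ small in terms of $n$, this forces $w=0$. Then $\F(g)=0$, and $g=\bar g$ by \eqref{eq:distance}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The case $n=2$ is Corollary \ref{cor:simon}. For $n\ge3$, choose an integer $s_n\ge2/\varepsilon_n$. If $s\ge s_n$, then
\[
\frac{\max\sec}{\min\sec}\le\frac{K_s}{K_{s+1}}=1+\frac{2s+n}{s(s+n-1)}\le1+\frac2s\le1+\varepsilon_n,
\]
so Theorem \ref{thm:ricci} applies. Since $K_{s+1}\le r_{\min}\le r_{\max}\le K_s$, no $K_l$ lies strictly between $r_{\min}$ and $r_{\max}$. Therefore $\sec\equiv K_l$, with $l\in\{s,s+1\}$.
\end{proof}

\end{document}
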